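\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{fact}[theorem]{Fact}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\U}{\mathcal U}
\newcommand{\V}{\mathcal V}
\newcommand{\Z}{\mathcal Z}
\newcommand{\eps}{\epsilon}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\av}[1]{\lVert#1\rVert_{\rm av}}
\newcommand{\hs}[1]{\lVert#1\rVert_{\rm HS}}
\newcommand{\inner}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\err}{err}
\DeclareMathOperator{\Real}{Re}

\title{The Paulsen Problem, Second-Order Moves,\\ and Optimal Bounds}
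\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Paulsen problem asks how far an $\eps$-nearly equal norm Parseval frame of $n$ vectors in dimension $d$ can be from an exact one. The conjectured bound $O(d\eps)$ on the squared distance was recently proved for complex frames, and it has been announced for real frames.

We prove a stronger statement over both fields: for any feasible prescribed norms, the squared distance is at most an absolute constant times the $\ell_1$-violation of the constraints. We also find the leading constant. The worst-case squared distance is $(1+o(1))d\eps$ when $n\ge2d$, $d\to\infty$, $\eps\to0$ and $\eps n\to\infty$. Finally, we determine the dependence on the dimension in the operator Paulsen problem, for $k$ matrices with $m$ rows. The best bound linear in $\eps$ is $\Theta(m\eps)$ for every $k\ge3$, and it is $\Theta(m^2\eps)$ for $k=2$. Our main tool is a move that corrects the constraints at second order when scaling is slow.
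\end{abstract}

\section{Introduction}

Let $\F$ be $\R$ or $\C$, and let $1\le d\le n$. We identify vectors $u_1,\ldots,u_n\in\F^d$ with the matrix $U$ that has them as columns. We call $U$ a Parseval frame if $UU^*=I_d$, and an equal norm Parseval frame if also $\norm{u_j}^2=d/n$ for all $j$. For $0\le\eps\le1$, it is an $\eps$-nearly equal norm Parseval frame if
\[
(1-\eps)I_d\preceq UU^*\preceq(1+\eps)I_d
\quad\text{and}\quad
(1-\eps)\frac dn\le\norm{u_j}^2\le(1+\eps)\frac dn\quad\text{for all }j.
\]

\begin{definition}[the Paulsen problem]
Determine
\[
f(d,n,\eps):=\max_U\min_V\norm{U-V}_F^2,
\]
where $U$ ranges over the $\eps$-nearly equal norm Parseval frames in $\F^{d\times n}$ and $V$ ranges over the exact ones.
\end{definition}

Kwok, Lau, Lee and Ramachandran~\cite{KLLR} introduced a version for an operator, meaning a tuple $\U=(U_1,\ldots,U_k)$ of matrices in $\F^{m\times n}$. Put $\norm{\U}^2=\sum_i\norm{U_i}_F^2$. The operator is $\eps$-nearly doubly stochastic if
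\[
(1-\eps)I_m\preceq\sum_iU_iU_i^*\preceq(1+\eps)I_m
\quad\text{and}\quad
(1-\eps)I_n\preceq\frac nm\sum_iU_i^*U_i\preceq(1+\eps)I_n,
\]
and it is doubly stochastic if this holds with $\eps=0$. We call the format $(k,m,n)$ admissible if it contains a doubly stochastic operator.

\begin{definition}[the operator Paulsen problem]
For an admissible format, determine
\[
h(k,m,n,\eps):=\max_{\U}\min_{\V}\norm{\U-\V}^2,
\]
where $\U$ is $\eps$-nearly doubly stochastic and $\V$ is doubly stochastic.
\end{definition}

\subsection{History and Motivations}

The problem comes from the search of Holmes and Paulsen~\cite{HP} for frames that are robust to erasures. Numerical methods return only approximate frames, and a bound on $f$ certifies that an exact frame lies nearby. Cahill and Casazza~\cite{CC} showed that the problem is equivalent to finding a nearby projection with constant diagonal, and they asked whether $f=O(d\eps)$. This order cannot be improved in general. The operator version asks the same question for the Kraus operators of a nearly unital quantum channel, with their number held fixed.

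\subsection{Previous Work on the Paulsen Problem}

The first bounds~\cite{BC,CFM} depended on $n$. The paper~\cite{KLLR} removed this dependence, proving $f=O(d^{13/2}\eps)$. It also proved $h=O(m^2n\eps)$, and asked whether its improvement for frames extends to operators. Hamilton and Moitra~\cite{HM} then proved $f\le20d^2\eps$.

Ramachandran~\cite{Ram} obtained $O(d\eps)$ when $n\ge Cd$ and either $n\le e^{d/C}$ or $\eps\le1/(Cd)$. Lau and Ramachandran~\cite[Section 7]{LR} have announced $O(d\eps)$ for real frames without restrictions; to our knowledge the proof has not appeared. The closest earlier work is by Mixon, Needham and Shonkwiler~\cite{MNS}, who proved $f\le3d\eps$ over $\C$. Their argument needs complex scalars, and its bound depends on the largest error in a single norm.

\subsection{Results and Techniques}

Our main result replaces the largest error by the total error, and allows any feasible norms. We write $\norm{\cdot}_1$ for the trace norm of a matrix and for the $\ell_1$-norm of a vector. All constants in $O(\cdot)$ are absolute.

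\begin{theorem}\label{t:main}
Let $c\in[0,1]^n$ with $\sum_jc_j=d$. For every $U\in\F^{d\times n}$ there is a Parseval frame $V\in\F^{d\times n}$ with $\norm{v_j}^2=c_j$ for all $j$ and
\[
\norm{U-V}_F^2=O\Big(\norm{UU^*-I_d}_1+\sum_{j=1}^n\big|\norm{u_j}^2-c_j\big|\Big).
\]
In particular, $f(d,n,\eps)=O(d\eps)$ over both $\R$ and $\C$.
\end{theorem}

The last sentence is, for real frames, the bound announced in~\cite{LR}. To our knowledge the general inequality is new over both fields.

Scaling changes the norms at first order, and it is slow when the frame nearly splits into orthogonal pieces. In that case we rotate one piece slightly into another. This has almost no first-order effect, and its second-order effect transfers mass $\delta$ at squared cost $O(\delta)$. Convex duality shows that one of the two moves always makes progress.

Our second result identifies the leading constant.

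\begin{theorem}\label{t:constant}
Let $n>d$ and $\eps>0$, and put $r=\min\{d,n-d\}$ and $\theta=d\eps/r$. Over both $\R$ and $\C$,
\[
f(d,n,\eps)\le\big(1+O(\theta^{1/4}+r^{-1/4})\big)\,d\eps .
\]
If $\theta\le1/4$, then $f(d,n,\eps)\ge\big(1-\eps-\frac1d-\frac1{\eps n}\big)d\eps$. Hence $f=(1+o(1))d\eps$ whenever $r\to\infty$, $\theta\to0$ and $\eps n\to\infty$.
\end{theorem}

Our third result answers the question about operators. The answer depends on $k$.

\begin{theorem}\label{t:operator}
The following hold over both $\R$ and $\C$, for all admissible formats.
\begin{enumerate}[(a)]
\item If $k\ge3$, then $h(k,m,n,\eps)=O(m\eps)$. This is optimal, as $h(k,m,m,\eps)\ge\lfloor m/2\rfloor\eps$ for $k\ge2$.
\item For every $k$ we have $h(k,m,n,\eps)\le2m^2\eps$. For $k=2$ the factor $m^2$ is necessary, as $h(2,m,m+1,1/m)\ge m/60$ for $m\ge2$.
\end{enumerate}
\end{theorem}

The upper bounds in Theorems~\ref{t:constant} and~\ref{t:operator}(a) come from minimizing the squared distance plus a penalty for the error. If much error remained at the minimizer, then a dimension count would give a direction of negative curvature.

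\subsection{Related Work on Perturbation, Curvature, and Castling}

Random perturbation was first used for this problem in~\cite{KLLR}, to speed up scaling. In our proof the noise itself corrects the error. The frames $W\cos\alpha+W'\sin\alpha$ of~\cite{MNS} also work at second order; there the first-order term is cancelled exactly by complex phases.

The dimension count in Section~\ref{s:constant} is modelled on the rank bound for semidefinite programs~\cite{Barvinok,Pataki} and its use in~\cite{BVB}. The one in Section~\ref{s:operator} is a robust form of counting negative directions for the squared norm of a moment map~\cite{Kirwan}. Castling is due to Sato and Kimura~\cite{SK}, and it was used in~\cite{BRV} to decide when balanced tensors exist. Naimark complements were brought to the Paulsen problem in~\cite{CC}. The upper bound in Theorem~\ref{t:operator}(b) adapts the argument of~\cite{HM}.

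\subsection{Organization and Overview}

Section~\ref{s:background} collects three elementary lemmas. Section~\ref{s:total} proves Theorem~\ref{t:main}, and Section~\ref{s:constant} uses it to prove Theorem~\ref{t:constant}. Section~\ref{s:operator} proves Theorem~\ref{t:operator} and is independent of Sections~\ref{s:total} and~\ref{s:constant}.

\section{Frames, Projections, and Rotations}\label{s:background}

Projections are always orthogonal, $\diag A$ is the vector of diagonal entries of $A$, and $e_j$ is a standard basis vector. Over $\R$, unitary means orthogonal. We often use $\norm{\diag A}_1\le\norm A_1$ and $\norm{AB}_1\le\norm A_F\norm B_F$.

\subsection{Reducing Frames to Projections}

\begin{lemma}\label{l:polar}
Write $U=(UU^*)^{1/2}W$ with $W$ Parseval. Then both $\norm{U-W}_F^2$ and $\sum_j\big|\norm{u_j}^2-\norm{w_j}^2\big|$ are at most $\norm{UU^*-I}_1$. Also $\norm{U-W}_F\le\norm{UU^*-I}_F$.
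\end{lemma}
\begin{proof}
The factorization comes from the singular value decomposition. We have $\norm{U-W}_F^2=\sum(\sqrt\lambda-1)^2$, summed over the eigenvalues of $UU^*$, and $(\sqrt\lambda-1)^2\le\min\{|\lambda-1|,|\lambda-1|^2\}$. The differences of squared norms form the diagonal of $W^*(UU^*-I)W$.
\end{proof}

A Naimark complement $W_\perp$ of a Parseval frame $W$ consists of rows that complete $W$ to a unitary matrix. The next lemma is known; see~\cite{CC} and~\cite[Lemma 6]{MNS}.

\begin{lemma}\label{l:angles}
For Parseval frames $W,V\in\F^{d\times n}$, with minima taken over unitary matrices $O$,
\[
\min_O\norm{W_\perp-OV_\perp}_F=\min_O\norm{W-OV}_F\le\norm{W^*W-V^*V}_F.
\]
\end{lemma}
\begin{proof}
Let $\sigma_i\in[0,1]$ be the singular values of $WV^*$. The squares of the last two quantities are $2\sum(1-\sigma_i)$ and $2\sum(1-\sigma_i^2)$, which gives the inequality. With $B=WV_\perp^*$, we have $(WV^*)(WV^*)^*=I-BB^*$ and $(W_\perp V_\perp^*)^*(W_\perp V_\perp^*)=I-B^*B$. So $WV^*$ and $W_\perp V_\perp^*$ have the same singular values apart from ones, which gives the equality.
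\end{proof}

\subsection{Formulas for Rotating a Projection}

For a projection $P$ we write $Q=I-P$. Given a matrix $X=QXP$, define the rotated projection $P_X=e^{X-X^*}Pe^{X^*-X}$.

\begin{lemma}\label{l:rotate}
We have
\begin{enumerate}[(i)]
\item $\norm{P_X-P}_F\le\sqrt2\norm X_F$;
\item $\norm{P_X-P-(X+X^*)}_1\le2\norm X_F^2$;
\item $\norm{P_X-P-(X+X^*)-(XX^*-X^*X)}_1\le\frac43\norm{XX^*X}_1$.
\end{enumerate}
\end{lemma}
\begin{proof}
Since $X^2=0$, the first three derivatives of $t\mapsto P_{tX}$ at zero are
\[
X+X^*,\qquad 2(XX^*-X^*X),\qquad-4(XX^*X+X^*XX^*).
\]
The derivatives at other times are unitary conjugates of these. Now apply Taylor's theorem.
\end{proof}

\section{The Paulsen Problem with Total Error}\label{s:total}

Fix $c\in[0,1]^n$ with sum $d$. In this section $P$ is an $n\times n$ projection of rank $d$, and its error is $\err(P)=\norm{c-\diag P}_1$.

\subsection{Total Movement}

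The second-order term in Lemma~\ref{l:rotate} adds a positive semidefinite matrix on the range of $Q$ and subtracts one on the range of $P$. We first put the error in the same form.

\begin{definition}[splitting]
A splitting of $P$ of mass $\tau$ is a pair of matrices with
\[
0\preceq\Sigma_+\preceq Q,\qquad0\preceq\Sigma_-\preceq P,\qquad\tr\Sigma_\pm=\tau,\qquad c-\diag P=\diag\Sigma_+-\diag\Sigma_- .
\]
\end{definition}

\noindent{\bf Proof Steps:} We will prove the following two propositions in Subsections~\ref{ss:split} and~\ref{ss:move}. Put $\rho=1/200$.

\begin{proposition}\label{p:split}
If $\err(P)=\delta$, then some rank $d$ projection $P'$ with $\norm{P-P'}_F\le4\sqrt\delta$ has a splitting of mass at most $\delta/2$.
\end{proposition}

\begin{proposition}\label{p:move}
If $P$ has a splitting of mass $\tau$, then there is $X=QXP$ with $\norm X_F^2\le2\tau$ and $\err(P_X)\le(2-\rho^2)\tau$.
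\end{proposition}

Assuming them, we obtain the projection form of the main theorem.

\begin{theorem}\label{t:projection}
There is a projection $P_\infty$ with diagonal $c$ and $\norm{P-P_\infty}_F^2\le10^{12}\err(P)$.
\end{theorem}
\begin{proof}
Apply the two propositions in turn to a projection of error $\delta$. By Lemma~\ref{l:rotate}(i), it moves by at most $4\sqrt\delta+\sqrt{2\delta}\le6\sqrt\delta$, and its error becomes at most $(1-\rho^2/2)\delta$. Repeating this gives a convergent sequence of projections whose errors tend to zero. The total movement is at most
\[
6\sqrt{\err(P)}\sum_{l\ge0}(1-\rho^2/2)^{l/2}\le\frac{24}{\rho^2}\sqrt{\err(P)}\le10^6\sqrt{\err(P)}.\qedhere
\]
\end{proof}

\subsection{Splitting the Error}\label{ss:split}

\begin{proof}[Proof of Proposition~\ref{p:split}]
Let $A$ and $B$ be the nonnegative diagonal matrices with
\[
A_{jj}^2=\frac{c_j}{P_{jj}}\ \text{ if }P_{jj}>c_j,\qquad
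B_{jj}^2=\frac{1-c_j}{1-P_{jj}}\ \text{ if }P_{jj}<c_j,
\]
and all other diagonal entries equal to one. Both are contractions. Put
\[
T_1=APA\quad\text{and}\quad T=I-B(I-T_1)B.
\]
Then $0\preceq T_1,T\preceq I$ and $\diag T=c$. The matrix $T_1$ has rank at most $d$ and trace $d-\delta/2$.

The matrix $I-T$ has the same eigenvalues as $(I-T_1)^{1/2}B^2(I-T_1)^{1/2}\preceq I-T_1$. Hence each ordered eigenvalue of $T$ is at least the corresponding eigenvalue of $T_1$, and the largest $d$ eigenvalues of $T$ sum to at least $d-\delta/2$. Let $P'$ project onto the corresponding eigenvectors, and set
\[
\Sigma_-=P'(I-T)P',\qquad\Sigma_+=(I-P')T(I-P').
\]
Then $T=P'+\Sigma_+-\Sigma_-$ and $\tr T=d$. So this is a splitting of $P'$ of mass $\tau\le\delta/2$.

It remains to bound the distance. For $0\preceq M\preceq I$ and a diagonal $0\preceq D\preceq I$,
\[
\norm{M-DMD}_F^2\le4\norm{(I-D)M}_F^2\le4\sum_j(1-D_{jj})^2M_{jj}\le4\tr(M-DMD).
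\]
Each of the two steps $P\to T_1\to T$ changes the trace by $\delta/2$, so $\norm{P-T}_F\le2\sqrt{2\delta}$. Finally $\norm{T-P'}_F^2=\tr\Sigma_+^2+\tr\Sigma_-^2\le\delta$, and $2\sqrt2+1<4$.
\end{proof}

\subsection{First-Order and Second-Order Moves}\label{ss:move}

We now prove Proposition~\ref{p:move}. Assume $\tau>0$, and put $p=\diag\Sigma_+$ and $q=\diag\Sigma_-$.

Suppose first that some $X=QXP$ with $\norm X_F\le\rho\sqrt\tau$ satisfies
\[
\norm{p-q-\diag(X+X^*)}_1\le(2-3\rho^2)\tau.
\]
Then $\err(P_X)\le(2-\rho^2)\tau$ by Lemma~\ref{l:rotate}(ii), and we are done. From now on we assume that there is no such $X$.

\subsubsection*{A Nearly Invariant Cut}

By the minimax theorem, there is a diagonal matrix $Y$ with entries $y_j\in[-1,1]$ such that
\[
\inner y{p-q}-2\rho\sqrt\tau\norm{QYP}_F\ge(2-3\rho^2)\tau .
\]
Since $p$ and $q$ both sum to $\tau$, this says that
\begin{equation}\label{e:cut}
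\sum_j(1-y_j)p_j+\sum_j(1+y_j)q_j+2\rho\sqrt\tau\norm{QYP}_F\le3\rho^2\tau,
\end{equation}
and every term on the left is nonnegative. Let $Y_+,Y_-\succeq0$ be the positive and negative parts of $Y$. The quantity $2\norm{QYP}_F^2=\sum_{i,j}|P_{ij}|^2(y_i-y_j)^2$ does not increase when we pass to either part. Therefore
\begin{equation}\label{e:commute}
\norm{QY_\pm P}_F\le\tfrac32\rho\sqrt\tau .
\end{equation}

\subsubsection*{A Random Direction}

Take eigendecompositions $\Sigma_+=\sum_a\alpha_af_af_a^*$ and $\Sigma_-=\sum_b\beta_bh_bh_b^*$. With independent standard real Gaussians $g_{ab}$, let
\[
X_0=\tau^{-1/2}\sum_{a,b}g_{ab}\sqrt{\alpha_a\beta_b}\,f_ah_b^*.
\]
Then $X_0=QX_0P$, $\E X_0X_0^*=\Sigma_+$, $\E X_0^*X_0=\Sigma_-$ and $\E\norm{X_0}_F^2=\tau$. Each of $\sum\alpha_a^2$ and $\sum\beta_b^2$ is at most $\min\{\tau,\tau^2\}$, so Isserlis' formula gives
\begin{equation}\label{e:fourth}
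\E\norm{X_0^*X_0}_F^2=\sum_a\alpha_a^2+\sum_b\beta_b^2+\tau^{-2}\sum_a\alpha_a^2\sum_b\beta_b^2\le3\tau .
\end{equation}
The entry $\xi=(X_0X_0^*)_{jj}$ is a nonnegative quadratic form in Gaussians with mean $p_j$. Hence $\E\xi^2\le3p_j^2$, and for any $t$,
\[
\E|p_j-t^2\xi|\le p_j\sqrt{1-2t^2+3t^4}\le p_j\big(1-t^2+\tfrac32t^4\big).
\]
The same holds for $X_0^*X_0$ and $q$. Summing over $j$,
\begin{equation}\label{e:gain}
\E\norm{p-q-t^2\diag(X_0X_0^*-X_0^*X_0)}_1\le(2-2t^2+3t^4)\tau .
\end{equation}

\subsubsection*{Removing the First-Order Term}

The diagonal of $X_0$ may be much larger than $\tau$, so we use the cut to modify it. Let
\[
X_1=QY_+X_0Y_-P.
\]
The singular values of $X_1$ are at most those of $X_0$. We have
\[
X_1=Y_+X_0Y_--Y_+X_0(PY_-Q)-(PY_+Q)X_0Y_-P.
\]
The first term has zero diagonal, because $Y_+Y_-=0$. So~\eqref{e:commute} gives
\begin{equation}\label{e:first}
\E\norm{\diag X_1}_1\le3\rho\sqrt\tau\,\E\norm{X_0}_F\le3\rho\tau .
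\end{equation}
Next, $\norm{X_0-X_1}_F\le\norm{(I-Y_+)X_0}_F+\norm{X_0(I-Y_-)}_F$. The expected squares of these two terms are at most $\sum(1-y_j)p_j$ and $\sum(1+y_j)q_j$. By~\eqref{e:cut}, $\E\norm{X_0-X_1}_F^2\le6\rho^2\tau$. It follows that
\begin{equation}\label{e:second}
\E\norm{X_1X_1^*-X_0X_0^*}_1\le2\,\E\big[\norm{X_0}_F\norm{X_0-X_1}_F\big]\le5\rho\tau,
\end{equation}
and likewise for $X_1^*X_1-X_0^*X_0$. Finally, by~\eqref{e:fourth},
\begin{equation}\label{e:third}
\tfrac43\E\norm{X_1X_1^*X_1}_1\le\tfrac43\E\big[\norm{X_0}_F\norm{X_0^*X_0}_F\big]\le3\tau .
\end{equation}

Take $X=tX_1$ with $t=1/10$. Lemma~\ref{l:rotate}(iii) and \eqref{e:gain}--\eqref{e:third} give
\[
\E\big[\err(P_X)+\norm X_F^2\big]\le\big(2-2t^2+3t^4+6\rho t+10\rho t^2+3t^3+t^2\big)\tau=1.9968\,\tau .
\]
Since $1.9968<2-\rho^2$, some outcome satisfies both conclusions of Proposition~\ref{p:move}. \qed

\subsection{A Bound on the Paulsen Problem}

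\begin{proof}[Proof of Theorem~\ref{t:main}]
Let $\delta=\norm{UU^*-I}_1+\sum_j|\norm{u_j}^2-c_j|$. Lemma~\ref{l:polar} gives a Parseval frame $W$ with $\norm{U-W}_F^2\le\delta$ and $\err(W^*W)\le\delta$. Apply Theorem~\ref{t:projection} to $W^*W$, and write the resulting projection as $V^*V$ with $V$ Parseval. By Lemma~\ref{l:angles} we can choose $V$ so that $\norm{W-V}_F^2=O(\delta)$. The triangle inequality proves the first claim. For an $\eps$-nearly equal norm Parseval frame and $c_j=d/n$, we have $\delta\le2d\eps$.
\end{proof}

\section{The Leading Constant through Penalization}\label{s:constant}

We first remove almost all of the error at the optimal price. Theorem~\ref{t:main} then removes the rest at a negligible cost. Recall that $r=\min\{d,n-d\}$ and $\theta=d\eps/r$.

\subsection{Overview and Upper Bound}

\begin{proposition}\label{p:penalty}
Let $\gamma,\eps'>0$, and let $W$ be a Parseval frame with $|\norm{w_j}^2-d/n|\le\eps'd/n$ for all $j$. There is a Parseval frame $V$ such that $D:=\norm{V-W}_F^2\le(\frac12+2\gamma)d\eps'$ and
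\[
\sum_j\Big|\norm{v_j}^2-\frac dn\Big|\le\eps'+4d\eps'\Big(\sqrt{\frac2r}+\frac D{\gamma^2r}\Big).
\]
\end{proposition}

\begin{proof}[Proof of the upper bound in Theorem~\ref{t:constant}]
If $\theta>1/4$, the claim follows from Theorem~\ref{t:main}. Otherwise $\eps\le\theta\le1/4$. Given $U$, the Parseval frame $W=(UU^*)^{-1/2}U$ satisfies $\norm{U-W}_F\le\eps\sqrt d$ by Lemma~\ref{l:polar}. It meets the hypothesis of Proposition~\ref{p:penalty} with $\eps'=2\eps/(1-\eps)$.

Take $\gamma=\theta^{1/4}$. Then $D\le(1+O(\theta^{1/4}))d\eps$, and the total error of $V$ is $O(d\eps(r^{-1/2}+\theta^{1/2}))$. By Theorem~\ref{t:main}, the distance from $U$ to an equal norm Parseval frame is at most
\[
\eps\sqrt d+\sqrt D+O\big(\sqrt{d\eps}\,(r^{-1/4}+\theta^{1/4})\big)\le\big(1+O(r^{-1/4}+\theta^{1/4})\big)\sqrt{d\eps}.\qedhere
\]
\end{proof}

\subsection{Counting Negative Directions}

\begin{proof}[Proof of Proposition~\ref{p:penalty}]
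Put $\Lambda=\frac12+2\gamma$, $b=\eps'd/n$ and $\eta=b/(2d)$. Choose an even convex $C^2$ function $\phi$ with
\[
\phi(0)=0,\qquad\phi'=\Lambda\text{ on }[\eta,b],\qquad\phi(2b)>\Lambda nb.
\]
Let $V$ minimize $\norm{V-W}_F^2+\sum_j\phi(t_j)$ over all Parseval frames, where $t_j=\norm{v_j}^2-d/n$. The value at $W$ is at most $\Lambda nb$. This gives the bound on $D$, and also $|t_j|\le2b$ for all $j$.

Let $S_+=\{j:t_j\ge\eta\}$, $S_-=\{j:t_j\le-\eta\}$ and $\mu=\min\{|S_+|,|S_-|\}/n$. The $t_j$ sum to zero, so their positive and negative parts have equal sums. Hence
\[
\sum_j|t_j|\le2(n\eta+2b\mu n)=\eps'+4d\eps'\mu,
\]
and it remains to bound $\mu$.

{\bf Optimality conditions:} Let $Y$ be diagonal with entries $y_j=\phi'(t_j)$. Then $y_j\ge\Lambda$ on $S_+$ and $y_j\le-\Lambda$ on $S_-$. The constraint $VV^*=I$ is regular, so there is a self-adjoint multiplier $Z$ with
\begin{equation}\label{e:lagrange}
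W-V=ZV+VY.
\end{equation}
If $EV^*=0$ and $\Real\inner{Ee_j}{v_j}=0$ for all $j$, then $E$ is a tangent direction along which the terms containing $\phi''$ vanish. For such $E$ the second-order condition reads
\begin{equation}\label{e:hessian}
\norm E_F^2+\tr(E^*ZE)+\tr(EYE^*)\ge0 .
\end{equation}

Let $P=V^*V$ and $Q=I-P$. Let $N_+$ be the number of eigenvalues of $Z$ that are at most $\gamma-\Lambda$. Let $N_-$ be the corresponding number for $QYQ$ acting on the range of $Q$. Consider the span of the matrices $fh^*$, where $f$ and $h$ are eigenvectors counted by $N_+$ and $N_-$. Every $E$ in this span has $EV^*=0$, and the left side of~\eqref{e:hessian} is at most $(1+2\gamma-2\Lambda)\norm E_F^2=-2\gamma\norm E_F^2$. So no nonzero $E$ in the span satisfies the $n$ remaining real linear conditions. Therefore
\begin{equation}\label{e:count}
N_+N_-\le n .
\end{equation}

{\bf Bounding $N_+$:} In an eigenbasis of $Z$, with eigenvalues $z_a$, equation~\eqref{e:lagrange} gives $\sum_{a,j}(z_a+y_j)^2|V_{aj}|^2=D$. If $j\in S_+$ and $z_a>\gamma-\Lambda$, then $z_a+y_j>\gamma$. The rows of $V$ are unit vectors, so
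\[
\mu d\le\sum_{j\in S_+}\norm{v_j}^2\le N_++D/\gamma^2 .
\]

{\bf Bounding $N_-$:} Multiplying~\eqref{e:lagrange} on the right by $Q$ gives $\norm{PYQ}_F^2=\norm{VYQ}_F^2\le D$. Let $\Pi\preceq Q$ be the spectral projection of $QYQ$, on the range of $Q$, for the eigenvalues above $\gamma-\Lambda$. The identity $(QYQ-y_jI)Qe_j=-QYPe_j$ shows that $\gamma\norm{\Pi e_j}\le\norm{QYPe_j}$ for $j\in S_-$. Hence
\[
\mu(n-d)\le\sum_{j\in S_-}Q_{jj}\le N_-+\sum_{j\in S_-}\norm{\Pi e_j}^2\le N_-+D/\gamma^2 .
\]

Put $\nu=\mu-D/(\gamma^2r)$. If $\nu>0$, then the last two bounds and~\eqref{e:count} give $\nu^2d(n-d)\le n$. As $d(n-d)\ge rn/2$, we conclude that $\nu\le\sqrt{2/r}$.
\end{proof}

\subsection{Tight Example}

\begin{proof}[Proof of the lower bound in Theorem~\ref{t:constant}]
Put $d_1=\lfloor d/2\rfloor$, $d_2=d-d_1$ and $g_0=2\eps d_1/(1+\eps)$. Let
\[
n_1=\lfloor(d_1+g_0)n/d\rfloor,\qquad n_2=n-n_1,\qquad g=n_1d/n-d_1.
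\]
Then $g_0-d/n\le g\le g_0$, and $g_0-d/n$ is at least the claimed bound. So it suffices to show that $f\ge g$, and we may assume $g>0$.

We have $n_1\ge d_1$. Since $\theta\le1/4$, we have $g\le2\eps d_2\le d_2(n-d)/n$, and so $n_2=(d_2-g)n/d\ge d_2$. Take equal norm Parseval frames $F_i\in\F^{d_i\times n_i}$, and let
\[
U=\sqrt{1+\eps}\,F_1\oplus\sqrt{1-\eps}\,F_2.
\]
Its squared column norms are $d/n$ times $(1+\eps)d_1/(d_1+g)$ or $(1-\eps)d_2/(d_2-g)$. Both factors lie in $[1-\eps,1+\eps]$ because $0<g\le g_0$.

In an equal norm Parseval frame $V$, the first $n_1$ columns have total squared norm $d_1+g$. The first $d_1$ rows account for at most $d_1$ of this. So $V$ has squared norm at least $g$ on the lower left block, where $U$ is zero.
\end{proof}

\section{The Operator Paulsen Problem}\label{s:operator}

Call a format central if $m^2+n^2\le\frac34kmn$. We treat central formats in Subsections~\ref{ss:central} and~\ref{ss:saddle}. In Subsection~\ref{ss:castle} we reduce every admissible format with $k\ge3$ to this case. The remaining parts of Theorem~\ref{t:operator} are proved in Subsections~\ref{ss:scaling} and~\ref{ss:examples}.

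\subsection{Total Movement in Central Formats}\label{ss:central}

We use the error measure of~\cite{KLLR}. For an operator $\V$ of size $s=\norm{\V}^2$, let
\[
X=m\sum_iV_iV_i^*-sI_m,\qquad Y=n\sum_iV_i^*V_i-sI_n,\qquad\Delta(\V)=\frac1m\tr X^2+\frac1n\tr Y^2 .
\]
The matrices $X$ and $Y$ are traceless. For a tuple $\Z=(Z_1,\ldots,Z_k)$, define
\[
H\Z=(XZ_i+Z_iY)_{i=1}^k,\qquad J\Z=\Big(\sqrt m\sum_iZ_iV_i^*,\ \sqrt n\sum_iV_i^*Z_i\Big),
\]
and $q(\Z)=4\norm{J\Z}^2+2\inner{\Z}{H\Z}$. When $\V$ is replaced by $\V+\Z$, the matrix $X$ changes by the traceless part of $m\sum_i(Z_iV_i^*+V_iZ_i^*+Z_iZ_i^*)$, and similarly for $Y$. Expanding the squares gives
\begin{equation}\label{e:expand}
\Delta(\V+\Z)\le\Delta(\V)+4\Real\inner{\Z}{H\V}+q(\Z)+o(\norm{\Z}^2)\qquad\text{as }\Z\to0 .
\end{equation}
The key step says that a small gradient and almost nonnegative curvature force a small error.

\begin{proposition}\label{p:saddle}
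Let the format be central, $\norm{\V}=1$ and $0<t\le1/100$. Suppose that $\norm{H\V}\le t^{3/2}/20$ and that $q(\Z)\ge-t\norm{\Z}^2$ for all $\Z$. Then $\sqrt{\Delta(\V)}\le10t$.
\end{proposition}

Assuming this proposition, we bound the total movement.

\begin{theorem}\label{t:central}
In an admissible central format, for every $\U$ with $\norm{\U}=1$ there is $\V$ with $\norm{\V}=1$, $\Delta(\V)=0$ and $\norm{\U-\V}^2=O(\sqrt{\Delta(\U)})$.
\end{theorem}
\begin{proof}
Put $\sigma=\sqrt{\Delta(\U)}$ and $\kappa=20^{-5}$. If $\sigma>\kappa/100$, then any doubly stochastic operator divided by $\sqrt m$ will do. So assume $0<\sigma\le\kappa/100$.

Let $\V$ minimize $\Delta(\V)+\kappa\sigma\norm{\V-\U}^2$ over all operators. Comparison with $\U$ gives $\norm{\V-\U}\le\sqrt{\sigma/\kappa}\le0.1$, so $s\ge0.81$. By~\eqref{e:expand} and minimality,
\[
\norm{H\V}=\tfrac12\kappa\sigma\norm{\V-\U}\le\tfrac12\sqrt\kappa\,\sigma^{3/2}
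\quad\text{and}\quad q(\Z)\ge-\kappa\sigma\norm{\Z}^2 .
\]
Passing to $\U'=\V/\sqrt s$ divides $H\V$ by $s^{3/2}$ and $q$ by $s$. Thus $\U'$ satisfies the hypotheses of Proposition~\ref{p:saddle} with $t=\sigma/20$. We obtain
\[
\sqrt{\Delta(\U')}\le\sigma/2\quad\text{and}\quad\norm{\U'-\U}\le2\sqrt{\sigma/\kappa}.
\]
Now repeat. The movements are bounded by a geometric series with sum $O(\sqrt\sigma)$.
\end{proof}

\subsection{A Weighted Dimension Count}\label{ss:saddle}

The hypothesis on $q$ makes $J$ injective on the directions where $H$ is very negative. If $X$ and $Y$ are large, there are more such directions than the target of $J$ can accommodate. We count them with Lipschitz weights, so that the small gradient controls the error in the count.

\begin{proof}[Proof of Proposition~\ref{p:saddle}]
Choose bases in which $X$ and $Y$ are diagonal, with entries $x_a$ and $y_b$. Write $\av{\cdot}$ for the root mean square of the entries of a vector, and let $z_+=\max\{z,0\}$ and $z_-=(-z)_+$. The matrix $\pi_{ab}=\sum_i|(V_i)_{ab}|^2$ has row sums $(1+x_a)/m$ and column sums $(1+y_b)/n$. Also
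\[
G^2:=\norm{H\V}^2=\sum_{a,b}\pi_{ab}(x_a+y_b)^2 .
\]
For every $1$-Lipschitz function $\ell$, the triangle inequality in $L^2(\pi)$ gives
\begin{equation}\label{e:transfer}
\bigg|\Big(\frac1m\sum_a(1+x_a)\ell(x_a)^2\Big)^{1/2}-\Big(\frac1n\sum_b(1+y_b)\ell(-y_b)^2\Big)^{1/2}\bigg|\le G .
\end{equation}
Define
\[
\varphi(z)=(t-z)_+,\qquad\chi(z)=(z-3t)_+,\qquad\alpha=\av{\varphi(x)},\qquad\beta=\av{\chi(-y)} .
\]
The entries of $x$ have mean zero, so $\alpha\ge t$. We claim that $\beta<t$. Suppose instead that $\beta\ge t$.

{\bf The negative directions:} Let $\mathcal N$ be the space of tuples supported on the positions $(a,b)$ with $x_a<t$ and $y_b<-3t$. On $\mathcal N$ we have $\inner{\Z}{H\Z}\le-2t\norm{\Z}^2$, so the hypothesis gives $4\norm{J\Z}^2\ge3t\norm{\Z}^2$. From now on we restrict $J$ to $\mathcal N$. Its pseudoinverse $J^+$ is then a left inverse of norm at most $\sqrt{2/t}$.

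{\bf The weights:} Define self-adjoint maps on $\mathcal N$ and on the target of $J$ by
\[
F\Z=\big(\varphi(X)Z_i\chi(-Y)\big)_i,\qquad
F'(A,B)=\big(\varphi(X)A\chi(X),\ \varphi(-Y)B\chi(-Y)\big).
\]
Write $\hs{\cdot}$ for the Frobenius norm of an $\F$-linear map. The map $JFJ^+$ has the same nonzero eigenvalues as $F$. By Schur's inequality, the Frobenius norm is at least the $\ell_2$-norm of the eigenvalues. As $JJ^+$ is a projection, this gives
\begin{equation}\label{e:schur}
\hs F\le\hs{JFJ^+}\le\hs{F'}+\sqrt{2/t}\,\hs{JF-F'J} .
\end{equation}

{\bf The three norms:} First, $\hs F=\sqrt{kmn}\,\alpha\beta$. Second,
\[
\hs{F'}^2=m^2\alpha^2\av{\chi(x)}^2+n^2\av{\varphi(-y)}^2\beta^2 .
\]
Apply~\eqref{e:transfer} to $\chi$ and $\varphi$, and bound the weights $1+x_a$ and $1+y_b$ on their supports. Using $G\le t/200$, we get
\[
\av{\chi(x)}\le\beta+G\le1.02\beta,\qquad
\av{\varphi(-y)}\le\frac{\sqrt{1+t}\,\alpha+G}{\sqrt{1-t}}\le1.02\alpha .
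\]
Hence $\hs{F'}\le1.02\sqrt{m^2+n^2}\,\alpha\beta$. Third,
\[
(JF-F'J)\Z=\Big(\sqrt m\sum_i\varphi(X)Z_iE_i^*,\ \sqrt n\sum_i\tilde E_i^*Z_i\chi(-Y)\Big),
\]
where $E_i=V_i\chi(-Y)-\chi(X)V_i$ and $\tilde E_i=\varphi(X)V_i-V_i\varphi(-Y)$. As $\chi$ and $\varphi$ are $1$-Lipschitz, both $\sum\norm{E_i}_F^2$ and $\sum\norm{\tilde E_i}_F^2$ are at most $G^2$. Summing over the standard basis,
\[
\hs{JF-F'J}^2\le(m^2\alpha^2+n^2\beta^2)G^2\le(m^2+n^2)\alpha^2\beta^2G^2/t^2 .
\]
Substituting into~\eqref{e:schur} gives
\[
\sqrt{\frac{kmn}{m^2+n^2}}\le1.02+\frac{\sqrt2}{20}<\sqrt{\frac43}.
\]
This contradicts centrality and proves the claim.

It follows that $\av{y_-}\le\beta+3t\le4t$. The same argument applied to $(V_1^*,\ldots,V_k^*)$ gives $\av{x_-}\le4t$. By~\eqref{e:transfer} with $\ell(z)=z_+$, we have $\av{x_+}\le\av{y_-}+G\le5t$, and similarly $\av{y_+}\le5t$. Therefore $\Delta(\V)\le82t^2$.
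\end{proof}

\subsection{Reducing to Central Formats}\label{ss:castle}

Fix $k\ge3$ and an admissible format. Call $\U$ isometric if $\sum_iU_i^*U_i=I_n$. Its defect is the spectral norm of $\frac mn\sum_iU_iU_i^*-I_m$, and it is exact if the defect is zero. The exact operators are the doubly stochastic ones multiplied by $\sqrt{n/m}$.

For $\eps>0$, let $\psi_{m,n}(\eps)$ be the least number such that every isometric operator of defect at most $\eps$ is within distance $\psi_{m,n}(\eps)\sqrt{n\eps}$ of an exact one. Admissibility implies $n\le km$.

\begin{lemma}\label{l:castle}
The following hold, and the formats appearing on the right are admissible.
\begin{enumerate}[(i)]
\item If $\eps\ge1/2$, or $n=km$, or the format is central, then $\psi_{m,n}(\eps)=O(1)$.
\item (Castling) If $n'=km-n>0$, then $\psi_{m,n}(\eps)\le\psi_{m,n'}(\eps n/n')$.
\item (Swapping) If $\eps<1$, then $\psi_{m,n}(\eps)\le\sqrt\eps+(1-\eps)^{-1/2}\psi_{n,m}\big(\eps/(1-\eps)\big)$.
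\end{enumerate}
\end{lemma}
\begin{proof}
(i) Any two isometric operators are within distance $2\sqrt n$, which handles $\eps\ge1/2$. If $n=km$, then stacking the $U_i$ gives a unitary matrix, so the defect is zero. In a central format, apply Theorem~\ref{t:central} to $\U/\sqrt n$, which has $\Delta\le\eps^2$.

(ii) Stack the $U_i$ into a $km\times n$ matrix, and complete it to a unitary matrix. The new columns form an isometric operator $\U'$ of format $(k,m,n')$, with
\[
\sum_iU_iU_i^*+\sum_iU_i'U_i'^*=kI_m.
\]
So the defect of $\U'$ is $n/n'$ times that of $\U$. In particular, complements of exact operators are exact. Take the exact operator nearest to $\U'$ and pass to its complement. By Lemma~\ref{l:angles}, applied to the adjoints of the stacked matrices, this complement can be chosen at no greater distance from $\U$. Finally, the product of $n'$ and $\eps n/n'$ is $n\eps$.

(iii) Let $S=\frac mn\sum_iU_iU_i^*$. The operator $(S^{-1/2}U_i)_i$ is within distance $\eps\sqrt n$ of $\U$. The operator $(\sqrt{m/n}\,U_i^*S^{-1/2})_i$ is isometric of format $(k,n,m)$. Its defect is the spectral norm of $\sum_iU_i^*S^{-1}U_i-I_n$, which is at most $\eps/(1-\eps)$. Take the nearest exact operator, pass to adjoints, and multiply by $\sqrt{n/m}$. Admissibility of $(k,n,m)$ also follows by taking adjoints.
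\end{proof}

\begin{proof}[Proof of the upper bound in Theorem~\ref{t:operator}(a)]
We first show that $\psi_{m,n}(\eps)=O(1)$ always holds. Until case (i) of Lemma~\ref{l:castle} applies, swap if $m>n$ and castle if $m\le n$.

At a castling step the format is not central, so $\lambda=n/m\ge1$ satisfies $\lambda+1/\lambda>3k/4$. For $k\ge3$ we have $k/2+2/k\le3k/4$, and hence $\lambda>k/2$. This gives $\lambda>3k/4-2/k\ge19k/36$, and so
\[
n'/n=k/\lambda-1<0.9 .
\]
Thus each castling step decreases $m+n$ and multiplies the defect parameter by at least $10/9$. Two swaps are never consecutive, so the process ends.

Every swap occurs at a parameter below $1/2$, and the parameter never decreases. Listed from the last swap backwards, these parameters therefore satisfy $\eps_j\le\frac12(0.9)^j$ for $j=0,1,\ldots$. Hence $\sum_j\sqrt{\eps_j}\le14$ and $\prod_j(1-\eps_j)^{-1/2}\le e^5$. Unwinding the recursion gives $\psi_{m,n}(\eps)\le e^5(14+O(1))$.

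Now let $\U$ be $\eps$-nearly doubly stochastic. If $\eps>1/3$, then any doubly stochastic operator is within squared distance $O(m)=O(m\eps)$. Otherwise put $S=\sum_iU_iU_i^*$. The operator $(S^{-1/2}U_i)_i$ is within distance $\eps\sqrt m$ of $\U$. Its adjoint is isometric of format $(k,n,m)$, with defect at most $2\eps/(1-\eps)\le3\eps$. So $\U$ is within distance $\eps\sqrt m+\psi_{n,m}(3\eps)\sqrt{3m\eps}$ of a doubly stochastic operator.
\end{proof}

\subsection{A Bound for Any Number of Matrices}\label{ss:scaling}

Here we follow the plan of~\cite{HM}: perturb the input to be generic, scale it, and use the monotonicity of scaling. We need one standard fact.

\begin{fact}[\cite{KN,MFK}]\label{f:git}
If $\V$ is doubly stochastic, then some homogeneous polynomial of positive degree, invariant under the left-right action of $SL_m(\C)\times SL_n(\C)$, is nonzero at $\V$.
\end{fact}

\begin{lemma}\label{l:scaling}
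If $V_i=LU_iR$ for all $i$, with $L$ and $R$ positive definite, then
\[
\norm{\U-\V}^2\le m\Big\lVert\sum_i(V_iV_i^*-U_iU_i^*)\Big\rVert_1+m\Big\lVert\sum_i(V_i^*V_i-U_i^*U_i)\Big\rVert_1 .
\]
\end{lemma}
\begin{proof}
Choose bases in which $L$ and $R$ are diagonal, with entries $l_a$ and $r_b$. Put $M_{ab}=(l_a^2r_b^2-1)\sum_i|(U_i)_{ab}|^2$, so that $\norm{\U-\V}^2\le\sum_{a,b}|M_{ab}|$. Define
\[
w(z)=\#\{a:l_a<z\}+\#\{a:l_a\le z\}-m\in[-m,m].
\]
If $M_{ab}\ne0$, then $w(l_a)-w(1/r_b)$ is a nonzero integer with the same sign as $M_{ab}$. Hence
\[
\sum_{a,b}|M_{ab}|\le\sum_{a,b}\big(w(l_a)-w(1/r_b)\big)M_{ab}\le m\sum_a\Big|\sum_bM_{ab}\Big|+m\sum_b\Big|\sum_aM_{ab}\Big| .
\]
The row and column sums of $M$ are the diagonal entries of the two matrices in the statement.
\end{proof}

\begin{proof}[Proof of the upper bound in Theorem~\ref{t:operator}(b)]
The polynomial in Fact~\ref{f:git} is nonzero on a dense set of operators over $\F$. Let $\U'$ lie in this set. The closure of its orbit under $SL_m(\F)\times SL_n(\F)$ avoids zero. At a point of least norm in this closure, differentiating along traceless self-adjoint directions gives $X=0$ and $Y=0$. So some sequence of scalings $L\U'R$ converges to a doubly stochastic operator $\V$.

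By polar decomposition and compactness of the unitary groups, we may take each $L$ and $R$ to be positive definite. Then the inequality of Lemma~\ref{l:scaling} holds for $\U'$ and $\V$ by continuity. As $\U'$ tends to an $\eps$-nearly doubly stochastic $\U$, its right side tends to a limit of at most $2m^2\eps$.
\end{proof}

\subsection{Tight Examples}\label{ss:examples}

\begin{proof}[Proof of the lower bound in Theorem~\ref{t:operator}(a)]
We use the block obstruction of~\cite{CFM,MNS}. Let $l=\lfloor m/2\rfloor$, and take
\[
U_1=\sqrt{1-\eps}\,I_m,\qquad U_2=\sqrt{2\eps}\sum_{a=1}^le_ae_{a+l}^*,\qquad U_i=0\ \text{ for }i>2.
\]
This operator is $\eps$-nearly doubly stochastic. Split the rows and the columns after the first $l$ indices. The two off-diagonal blocks of $\U$ have norms $\sqrt{2\eps l}$ and $0$. In a doubly stochastic operator these blocks have a common norm $z$. So the squared distance is at least $(\sqrt{2\eps l}-z)^2+z^2\ge\eps l$.
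\end{proof}

\begin{proof}[Proof of the lower bound in Theorem~\ref{t:operator}(b)]
For every $l\ge1$, the $l\times(l+1)$ matrices
\[
K_1=\sum_{a=1}^l\sqrt{\frac a{l+1}}\,e_ae_{a+1}^*,\qquad K_2=\sum_{a=1}^l\sqrt{\frac{l+1-a}{l+1}}\,e_ae_a^*
\]
form a doubly stochastic pair. In particular the format $(2,m,m+1)$ is admissible.

Let $(V_1,V_2)$ be any doubly stochastic pair of this format. Then $V_1V_1^*=I_m-V_2V_2^*$ and $V_1^*V_1=\frac m{m+1}I_{m+1}-V_2^*V_2$. The squares of these two matrices have the same trace, so
\[
m-2\norm{V_2}_F^2=\frac{m^2}{m+1}-\frac{2m}{m+1}\norm{V_2}_F^2 .
\]
This forces $\norm{V_2}_F^2=m/2$.

Now take $l=\lceil m/2\rceil\le2m/3$, and let $U_1=I_{m-l}\oplus K_1$ and $U_2=0\oplus K_2$. Then $\sum_iU_iU_i^*=I_m$. The eigenvalues of $\frac{m+1}m\sum_iU_i^*U_i$ are $1+\frac1m$ and $1-\frac{m-l}{m(l+1)}$, so $\U$ is $\frac1m$-nearly doubly stochastic. But $\norm{U_2}_F^2=l/2\le m/3$. Hence its squared distance to every doubly stochastic pair is at least $(\sqrt{m/2}-\sqrt{m/3})^2\ge m/60$.
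\end{proof}

\section{Conclusions and Discussions}

The squared distance in the Paulsen problem is at most a constant times the total error, over both fields and for all feasible norms. The bound $O(m\eps)$ holds for operators with three or more matrices, and fails for two. Several questions remain.

\begin{enumerate}
\item The constant in Theorem~\ref{t:projection} is large and has not been optimized. For complex frames of moderate dimension, the bound $3d\eps$ of~\cite{MNS} is numerically better than ours. We do not know whether Theorem~\ref{t:main} holds with constant one when $U$ is Parseval.

\item Theorem~\ref{t:constant} does not determine the leading constant when $d\eps$ is comparable to $\min\{d,n-d\}$, or when $\min\{d,n-d\}$ or $\eps n$ stays bounded.

\item Our lower bound for $k=2$ uses rectangular matrices. For two square matrices, our bounds leave a gap between $m\eps$ and $m^2\eps$.

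\item Each round in the proof of Theorem~\ref{t:projection} uses an eigendecomposition, a convex program and Gaussian sampling. A total of $O(\log(\delta/\eta))$ rounds reduces the error from $\delta$ to $\eta$. We have not analyzed the bit complexity of this procedure.
\end{enumerate}

\begin{thebibliography}{99}

\bibitem{Barvinok} A. Barvinok. Problems of distance geometry and convex properties of quadratic maps. \emph{Discrete Comput. Geom.} 13, 1995.

\bibitem{BC} B. G. Bodmann and P. G. Casazza. The road to equal-norm Parseval frames. \emph{J. Funct. Anal.} 258, 2010.

\bibitem{BVB} N. Boumal, V. Voroninski and A. Bandeira. The non-convex Burer--Monteiro approach works on smooth semidefinite programs. \emph{NeurIPS}, 2016.

\bibitem{BRV} J. Bryan, Z. Reichstein and M. Van Raamsdonk. Existence of locally maximally entangled quantum states via geometric invariant theory. \emph{Ann. Henri Poincar\'e} 19, 2018.

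\bibitem{CC} J. Cahill and P. G. Casazza. The Paulsen problem in operator theory. \emph{Oper. Matrices} 7, 2013.

\bibitem{CFM} P. G. Casazza, M. Fickus and D. G. Mixon. Auto-tuning unit norm frames. \emph{Appl. Comput. Harmon. Anal.} 32, 2012.

\bibitem{HM} L. Hamilton and A. Moitra. The Paulsen problem made simple. \emph{Israel J. Math.} 246, 2021.

\bibitem{HP} R. B. Holmes and V. I. Paulsen. Optimal frames for erasures. \emph{Linear Algebra Appl.} 377, 2004.

\bibitem{KN} G. Kempf and L. Ness. The length of vectors in representation spaces. In \emph{Algebraic Geometry}, Lecture Notes in Math. 732, 1979.

\bibitem{Kirwan} F. Kirwan. \emph{Cohomology of Quotients in Symplectic and Algebraic Geometry}. Princeton University Press, 1984.

\bibitem{KLLR} T. C. Kwok, L. C. Lau, Y. T. Lee and A. Ramachandran. The Paulsen problem, continuous operator scaling, and smoothed analysis. \emph{STOC}, 2018. arXiv:1710.02587.

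\bibitem{LR} L. C. Lau and A. Ramachandran. Optimal bounds for Tyler's M-estimator for elliptical distributions. \emph{ALT}, PMLR 313, 2026. arXiv:2510.13751.

\bibitem{MNS} D. G. Mixon, T. Needham and C. Shonkwiler. Optimal bounds for the complex Paulsen problem. arXiv:2612.11269, 2026.

\bibitem{MFK} D. Mumford, J. Fogarty and F. Kirwan. \emph{Geometric Invariant Theory}. Third edition, Springer, 1994.

\bibitem{Pataki} G. Pataki. On the rank of extreme matrices in semidefinite programs and the multiplicity of optimal eigenvalues. \emph{Math. Oper. Res.} 23, 1998.

\bibitem{Ram} A. Ramachandran. \emph{Geodesic Convex Analysis of Group Scaling for the Paulsen Problem and the Tensor Normal Model}. PhD thesis, University of Waterloo, 2021.

\bibitem{SK} M. Sato and T. Kimura. A classification of irreducible prehomogeneous vector spaces and their relative invariants. \emph{Nagoya Math. J.} 65, 1977.

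\end{thebibliography}

\end{document}
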